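\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\LA}{\mathbb L^{+}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\hh}{\hat h}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title{Algebraic independence of multiplicative canonical heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The entropy of an automorphism of a solenoid is the logarithm of an
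algebraic number. The canonical height $\hh(P)$ of a rational point on an
elliptic curve is also an entropy, and is expected to be a number of a
different kind. For a curve of rank $r$ over $\Q$, the numbers $e^{\hh(P)}$
are shown to generate a field of transcendence degree at least $r-1$, and a
corresponding bound is found for every abelian variety over a number field.
For elliptic curves over $\Q$, both $\hh(P)$ and $e^{\hh(P)}$ are shown to be
transcendental outside at most $2^{r-1}$ subgroups of rank one. In rank at
least three the height is not proportional to a rational quadratic form, so
differences of heights are dense in the real line. The proofs use Fourier
series on the real locus, a zero estimate on a semiabelian variety, and
Philippon's criterion.
\end{abstract}
\maketitle

\section{Introduction}

Write $\LL$ for the $\Q$-vector space of real logarithms of positive algebraic
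numbers, and put
$$\LA=\LL+(\bar\Q\cap\R).$$
The Weil height of an algebraic number lies in $\LL$. By Yuzvinskii's formula,
so does the entropy of any automorphism of a finite-dimensional solenoid (see
\cite{LW}). The nature of these numbers is therefore understood: their
exponentials are algebraic, and they are zero or transcendental by Lindemann's
theorem.

Einsiedler, Everest and Ward \cite{EEW} attach to a rational point $P$ on an
elliptic curve a sequence of transformations whose entropy is the canonical
height $\hh(P)$. Much less is known about these entropies. Silverman has
conjectured that a non-zero canonical height is transcendental, and has asked
when its exponential is algebraic; both questions are recorded in
\cite{Nguyen}. For the canonical heights of polynomial maps, Nguyen
\cite{Nguyen} answered the second question and proved linear independence
results. His method uses the B\"ottcher coordinate, which the duplication map
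of an elliptic curve does not possess. Over function fields, canonical heights
on elliptic curves are all rational (see \cite{DG}).

This paper has two aims. The first and main one is to show that the
exponentials of canonical heights satisfy few algebraic relations.

\vskip.1in
\noindent{\bf Theorem} (see Section \ref{independence})
{\it Let $E$ be an elliptic curve over $\Q$, and let $\Gamma\subset E(\Q)$ be a
free abelian group of rank $r\ge2$.

\noindent1. The numbers $e^{\hh(P)}$, $P\in\Gamma$, generate a field of
transcendence degree at least $r-1$.

\noindent2. For all $(R_1,\dots,R_{r-1})\in\Gamma^{r-1}$ outside a
hypersurface, the numbers $e^{\hh(R_1)},\dots,e^{\hh(R_{r-1})}$ are
algebraically independent.

\noindent For an abelian variety of dimension $g$ and rank $r$ over a number
field $K$, the transcendence degree is at least $r/(g[K:\Q])-1$.}
\vskip.1in

We know of no algebraic independence statement for N\'eron--Tate heights in the
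literature, nor of a proof there that some two heights on an elliptic curve
have irrational ratio. The second aim is to confine the possible exceptions to
Silverman's conjecture to finitely many directions in $E(\Q)$. Write
$\pair PQ=\frac12\bigl(\hh(P+Q)-\hh(P)-\hh(Q)\bigr)$.

\vskip.1in
\noindent{\bf Theorem} (see Section \ref{transcendence})
{\it Let $E$ be an elliptic curve over $\Q$ of rank $r\ge1$.

\noindent1. If $Q\in E(\Q)$ has infinite order, then the group of $P\in E(\Q)$
with $\pair PQ\in\LA$ has rank at most one.

\noindent2. The points $P\in E(\Q)$ with $\hh(P)\in\LA$ lie in at most
$2^{r-1}$ subgroups of rank one. For every other rational point, both $\hh(P)$
and $e^{\hh(P)}$ are transcendental.}
\vskip.1in

This falls short of the full conjecture: the finitely many exceptional
subgroups are not excluded, so nothing is proved for curves of rank one (see
Remark \ref{rankone}).

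Both results come from one matrix. Its entries are values of division
polynomials in several variables, multiplied by monomials in some
indeterminates. For every non-zero complex value of the indeterminates, the
columns are independent. At one particular value, given by the height pairing,
the columns become theta functions sampled on a real torus. The Fourier
coefficients of these decay like a Gaussian, so the matrix is then very close
to one of much smaller rank.

Several ingredients are classical. The description of the height pairing by
extensions by tori is due to Bloch \cite{Bloch}; heights on such extensions,
and their vanishing, were studied by Bertrand \cite{Bertrand} and Chambert-Loir
\cite{CL}. The use of a period in Schneider's method goes back to Ramachandra
\cite{Ramachandra}. Large transcendence degrees on commutative algebraic groups
were obtained by Philippon \cite{Pcrit}, Waldschmidt \cite{W86} and Tubbs
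\cite{Tubbs}, and the tensor power in Lemma \ref{criterion} is Philippon's device
of redundant variables. The auxiliary variable in Section \ref{transcendence}
is modelled on Waldschmidt's five exponentials theorem \cite{W88}. Two features
give the exponents found here. The degree in the direction of the torus is
taken much larger than the degree on the abelian variety. Also, only the torus
coordinates are unknown, so the zero estimate needs no Diophantine hypothesis.

\section{Background on heights and theta functions}\label{background}

Let $A$ be an abelian variety of dimension $g$ over $\Q$ which is simple over
$\Q$. Let $\cL$ be an ample symmetric line bundle on $A$, rigidified at the
origin, with canonical height $\hh$. For an elliptic curve, the bundle of the
divisor $(0)$ gives the height used in \cite{EEW}. Fix two families
$$P_1,\dots,P_r\quad\text{and}\quad Q_1,\dots,Q_s\qquad(r\ge s\ge1)$$
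in $A(\Q)$. Each family is assumed to be linearly independent over $\Z$, but
the two may overlap. Write $nP=\sum n_aP_a$ and $jQ=\sum j_bQ_b$ for
$n\in\Z^r$ and $j\in\Z^s$.

Replacing $\cL$ by a power, or the points by a common multiple, multiplies the
pairings by a positive integer and affects none of our statements. So we assume
that the points lie in the identity component $A(\R)^0$, and that
$\cL=\cL_0^{2}$ with $\cL_0$ symmetric and very ample. Fix sections
$f_0,\dots,f_g$ of $\cL$ over $\Q$ for which $f_1/f_0,\dots,f_g/f_0$ are
algebraically independent.

Recall the following facts (see \cite[Sect.~9.5]{BG} and
\cite[Chap.~11]{Lang}). A rigidified line bundle on an abelian variety over
$\Q$ has a canonical metric $\|\cdot\|_v$ at each place $v$. These metrics
respect tensor products, pull-back by homomorphisms, and isomorphisms of
rigidified bundles. If $u$ is a non-zero rational element of the fibre of $\cL$
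at $R\in A(\Q)$, then
$$\hh(R)=-\sum_v\log\|u\|_v.$$
The term at a prime $p$ lies in $\Q\log p$, and almost all terms vanish. A global
section has bounded norm at every place, and norm at most $1$ at almost every
place. At infinity the curvature is translation invariant.

Let $\Lambda$ be the bundle on $A\times A$ with fibres
$\Lambda_{R,R'}=\cL_{R+R'}\otimes\cL_R^{-1}\otimes\cL_{R'}^{-1}$. The theorem of
the cube says that $\Lambda$ is additive in each variable, and gives isometries
\begin{equation}\label{cube}
\cL_{\sum m_iR_i}\cong\bigotimes_i\cL_{R_i}^{\,m_i^2}\otimes
\bigotimes_{i<k}\Lambda_{R_i,R_k}^{\,m_im_k}\qquad(m_i\in\Z).
\end{equation}
All these identifications are compatible, because an isomorphism of rigidified
bundles on a power of $A$ is unique.

Take for the $R_i$ the list $P_1,\dots,P_r,Q_1,\dots,Q_s$. In each of the lines
$\cL_{R_i}$ and $\Lambda_{R_i,R_k}$, choose the square of a non-zero rational
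element of the corresponding line for $\cL_0$. Call the element chosen in
$\Lambda_{P_a,Q_b}$ by the name $u_{ab}$. Then (\ref{cube}) gives rational
elements $u(n,j)\in\cL_{nP+jQ}$, all squares, with
\begin{equation}\label{lifts}
u(n,j)=u(n,0)\,u(0,j)\prod_{a,b}u_{ab}^{\,n_aj_b}.
\end{equation}
For each $v$ the function $\log\|u(n,j)\|_v$ is a quadratic form on $\Z^{r+s}$,
and this form is zero for almost all $v$. Put $\theta_{ab}=\|u_{ab}\|_\infty$.
Since $\sum_v\log\|u_{ab}\|_v=-2\pair{P_a}{Q_b}$, we have
\begin{equation}\label{theta}
\log\theta_{ab}\equiv-2\pair{P_a}{Q_b}\pmod{\LL}.
\end{equation}

\begin{definition}
The {\sl division values} are the rational numbers
$$W_i(n,j)=f_i(nP+jQ)/u(n,j)\qquad(0\le i\le g).$$
\end{definition}

These are versions of the elliptic divisibility sequences in \cite{EEW} and of
Stange's elliptic nets \cite{Stange}. Write $|\cdot|$ for the Euclidean norm.
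By the facts above, $|W_i(m)|_v\le C_v^{1+|m|^2}$ for $m\in\Z^{r+s}$, with
$C_v=1$ for almost all $v$. So there is an integer $\Delta\ge2$ with
\begin{equation}\label{size}
\Delta^{1+|m|^2}W_i(m)\in\Z\quad\text{and}\quad|W_i(m)|\le\Delta^{1+|m|^2}.
\end{equation}

Choose coordinates on the Lie algebra so that $\exp:\C^g\to A(\C)$ identifies
$\R^g/\Z^g$ with $A(\R)^0$. Choose a homomorphism $z:\Z^{r+s}\to\R^g$ with
$\exp z(n,j)=nP+jQ$.

\begin{lemma}\label{realtheta}
There are $\Z^g$-periodic entire functions $\phi_0,\dots,\phi_g$ on $\C^g$ and a
constant $C$ such that $|\phi_i(z)|\le e^{C(1+|\operatorname{Im}z|^2)}$ and
$$\phi_i\bigl(z(n,j)\bigr)=W_i(n,j)\,\|u(n,j)\|_\infty.$$
\end{lemma}

\begin{proof}
The curvature of $\exp^*\cL_0$ is given by a constant Hermitian matrix. Complex
conjugation preserves the metric, so this matrix is real. Hence there is a real
quadratic form $H$ for which the metric $e^{H(\operatorname{Im}z)}\|\cdot\|_\infty$
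is flat. As $\C^g$ is simply connected, $\exp^*\cL_0$ has a holomorphic frame
$\varepsilon$ with $\|\varepsilon(z)\|_\infty=e^{-H(\operatorname{Im}z)}$, unique
up to a constant of modulus one. The conjugate of $\varepsilon$ is another such
frame, so we may scale $\varepsilon$ to be real on $\R^g$. By uniqueness again,
translation by an element of $\Z^g$ multiplies $\varepsilon$ by $\pm1$. Thus
$\varepsilon^2$ is a periodic frame of $\exp^*\cL$.

Put $\phi_i=(f_i\circ\exp)/\varepsilon^2$. The growth estimate holds because
$\|f_i\|_\infty$ is bounded. Since $u(n,j)$ is the square of a real element, it
equals $\|u(n,j)\|_\infty\,\varepsilon(z(n,j))^2$, which gives the formula.
\end{proof}

\section{A criterion for algebraic independence}

We use the following special case of Philippon's criterion
\cite[Th\'eor\`eme 2.11]{Pcrit}; see also \cite[Sect.~2]{W86}.

\begin{theorem}[Philippon]\label{philippon}
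Let $\theta\in\C^q$, let $U$ be a neighbourhood of $\theta$, and let $a>1$.
Suppose that for every large integer $X$ there is a finite family of polynomials
in $\Z[T_1,\dots,T_q]$, with no common zero in $U$, each having degree at most $X$,
coefficients at most $e^X$ in modulus, and modulus at most $\exp(-X^a)$ at
$\theta$. Then $\trdeg\Q(\theta)\ge a-1$.
\end{theorem}

The {\sl size} of an integer polynomial will mean the larger of its degree and the
logarithm of the sum of the moduli of its coefficients. Two matrices are
{\sl $\delta$-close} if corresponding entries differ by at most $\delta$.

\begin{lemma}\label{criterion}
Let $\theta,U,a$ be as above, let $\mu,\eta>0$, and let $N=N(S)\asymp S^\mu$.
Suppose that for every large integer $S$ there is a matrix $M(T)$ over
$\Z[T_1,\dots,T_q]$, with $\nu$ columns, $1\le\nu\le N^{O(1)}$, such that

\noindent1. the entries have size at most $N^{1+o(1)}$;

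\noindent2. the columns of $M(T)$ are linearly independent for every $T\in U$;

\noindent3. $M(\theta)$ is $\exp(-N^a)$-close to a complex matrix $\tilde M$ of
rank at most $\nu N^{-\eta}$.

\noindent Then $\trdeg\Q(\theta)\ge a-1$.
\end{lemma}

\begin{proof}
Fix an integer $k>a/\eta$, and let $\rho$ be the rank of $\tilde M$. The Kronecker
power $\tilde M^{\otimes k}$ has $\nu^k$ columns and rank $\rho^k$. It sends the
$2^{\nu^k}$ vectors with entries in $\{0,1\}$ into a ball, for the supremum norm,
of radius $\exp(N^{1+o(1)})$ in a real space of dimension $2\rho^k$. This ball is
covered by $\exp(O(\rho^kN^a))$ balls of radius $\exp(-N^a)$, and
$\rho^kN^a=o(\nu^k)$. So two of the vectors have images in the same small ball.
Their difference $\xi$ is non-zero and has entries in $\{0,\pm1\}$.

The matrices $M(\theta)^{\otimes k}$ and $\tilde M^{\otimes k}$ are
$\exp(-N^a+N^{1+o(1)})$-close. Hence the coordinates of $M(T)^{\otimes k}\xi$ are
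integer polynomials of size at most $N^{1+o(1)}$, with modulus at most
$\exp(-N^a/2)$ at $\theta$. They have no common zero in $U$, since a tensor power
of an injective linear map is injective.

Given $1<a'<a$, choose $\epsilon>0$ with $a'(\mu+\epsilon)<a\mu$, and take
$S=\lfloor X^{1/(\mu+\epsilon)}\rfloor$. Theorem \ref{philippon} then applies with
exponent $a'$. Let $a'$ tend to $a$.
\end{proof}

\section{Matrices of division values}\label{matrices}

Return to the setting of Section \ref{background}. For a large integer $S$, put
$$\lambda=\frac{r-s}{g+s},\qquad L=\lfloor S^\lambda\rfloor,\qquad J=LS,\qquad N=LS^2.$$
Thus $N\asymp S^{\lambda+2}$, and
\begin{equation}\label{balance}
L^gJ^s\le S^r\ll L^gJ^s.
\end{equation}
Implied constants never depend on $S$. The exponent
\begin{equation}\label{azero}
a_0=\frac{2r/g-\lambda}{\lambda+2}=\frac{2rs+g(r+s)}{g(r+s+2g)}
\end{equation}
is chosen so that $(LN^{a_0})^{g/2}\asymp S^r$. Notice that $a_0>1$ exactly when
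$rs>g^2$.

For each $j\in\{0,\dots,J\}^s$, fix a decomposition $j=j^{(1)}+\dots+j^{(L)}$ with
every $j^{(l)}\in\{0,\dots,S\}^s$. A {\sl column index} is a pair $c=(\alpha,j)$,
where $j$ is as above and $\alpha=(\alpha_0,\dots,\alpha_g)$ is a vector of
non-negative integers with sum $L$. The number $\nu$ of column indices satisfies
$\nu\asymp S^r$. A {\sl row index} is a vector $n\in\{0,\dots,\kappa S\}^r$, where
the constant $\kappa$ will be fixed in Theorem \ref{zero}.

\begin{definition}\label{matrixdef}
Put
$$w(n,c)=\prod_{i=0}^gW_i(n,0)^{\alpha_i}\prod_{l=1}^LW_0(n,j^{(l)}).$$
By (\ref{size}), these numbers have a common denominator $\Delta_S=e^{O(N)}$. With
indeterminates $T=(T_{ab})$, let $M(T)$ be the matrix with entries
$$M(T)_{n,c}=\Delta_S\,w(n,c)\prod_{a,b}T_{ab}^{\,n_aj_b}.$$
When $s=1$ we use a second matrix $M^+(T,x)$, with further indeterminates
$x=(x_1,\dots,x_r)$. Its rows are indexed by $(n,t)$ with $0\le t\le(g+2)N$, its
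columns by $(c,i)$ with $0\le i<N$, and its entries are
$$M^+(T,x)_{(n,t),(c,i)}=M(T)_{n,c}\cdot
\Bigl[\Bigl(\frac d{dX}+j\Bigr)^tX^i\Bigr]_{X=n\cdot x}.$$
\end{definition}

The entries are integer polynomials. Those of $M$ have size $O(N)$, by
(\ref{size}) and because $SJ=N$. Those of $M^+$ have size $O(N\log N)$.

\begin{theorem}\label{zero}
There is a constant $\kappa$, independent of $S$, with the following properties.

\noindent1. The columns of $M(T)$ are independent for every $T\in(\C^*)^{rs}$.

\noindent2. If $s=1$, the columns of $M^+(T,x)$ are independent for every
$T\in(\C^*)^r$ and $x\in\C^r$.
\end{theorem}

This will be proved in the next section. At the point $\theta=(\theta_{ab})$, on the
other hand, the columns are very nearly dependent.

\begin{lemma}\label{lowrank}
For fixed $a>1$, the matrix $M(\theta)$ is $\exp(-2N^a)$-close to a matrix of rank
$O(\nu N^{(a-a_0)g/2})$.
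\end{lemma}

\begin{proof}
Define
$$\Phi_c(z)=\prod_{i=0}^g\phi_i(z)^{\alpha_i}\prod_{l=1}^L\phi_0\bigl(z+z(0,j^{(l)})\bigr).$$
By Lemma \ref{realtheta} and (\ref{lifts}),
\begin{equation}\label{sample}
M(\theta)_{n,c}=\frac{\Delta_S}{\|u(n,0)\|_\infty^{2L}}\cdot
\Phi_c\bigl(z(n,0)\bigr)\cdot\prod_{l=1}^L\frac1{\|u(0,j^{(l)})\|_\infty}.
\end{equation}
The first factor depends only on the row and the last only on the column, and
both are at most $e^{O(N)}$.

The function $\Phi_c$ is $\Z^g$-periodic and entire, with
$|\Phi_c(z)|\le e^{2CL(1+|\operatorname{Im}z|^2)}$. Compute its Fourier coefficient
at $k\in\Z^g$ by integrating over $\operatorname{Im}z=-\pi k/(2CL)$. This gives
$$|\hat\Phi_c(k)|\le\exp\Bigl(2CL-\frac{\pi^2|k|^2}{2CL}\Bigr).$$
In (\ref{sample}), replace $\Phi_c$ by the part of its Fourier series with
$|k|^2\le C'LN^a$. The points $z(n,0)$ are real, so for a large enough constant $C'$
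this changes each entry by at most $\exp(-2N^a)$. Each remaining frequency
contributes a matrix of rank at most one. The number of these frequencies is
$O((LN^a)^{g/2})=O(\nu N^{(a-a_0)g/2})$.
\end{proof}

\section{A zero estimate}

We prove Theorem \ref{zero} by the method of Masser and W\"ustholz \cite{MW} and
Philippon \cite{Pzero}, expressed through intersection numbers as in
\cite{Nakamaye}. The argument is given in full because the separate dependence on
$L$ and $J$ is essential.

Let $\cP_b$ be the restriction of $\Lambda$ to $A\times\{Q_b\}$, an element of
$\operatorname{Pic}^0(A)$. Let $\pi:G\to A$ be the complex variety of tuples
$y=(y_1,\dots,y_s)$, where $y_b$ is a non-zero element of $\cP_b$ and all the $y_b$
lie over the same point $\pi(y)$. The additivity of $\Lambda$ in its first variable
makes $G$ a commutative group, an extension of $A$ by $\mathbb G_m^s$.

For $0\ne j\in\Z^s$ the point $jQ$ has infinite order. Since $\cL$ is ample,
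$\cP^j=\bigotimes\cP_b^{\,j_b}$ is then a non-trivial element of
$\operatorname{Pic}^0(A)$, and has no non-zero section. Decomposing under the torus
gives
\begin{equation}\label{antiaffine}
\mathcal O(G)=\bigoplus_{j\in\Z^s}H^0(A,\cP^j)=\C.
\end{equation}

The formula $h_j(y)=f_0(\pi(y)+jQ)/(u(0,j)\,y^j)$ defines a non-zero section $h_j$
of $\pi^*\cL$. For a column index $c=(\alpha,j)$, put
$$F_c=\prod_{i=0}^g(\pi^*f_i)^{\alpha_i}\prod_{l=1}^Lh_{j^{(l)}}\ \in H^0(G,\pi^*\cL^{2L}).$$
These sections are linearly independent. Indeed the torus acts on $F_c$ with weight
$-j$, and for fixed $j$ the monomials of degree $L$ in the $f_i$ are independent.

Given $T\in(\C^*)^{rs}$, let $\gamma_a=(T_{ab}^{-1}u_{ab})_b$, a point of $G$ above
$P_a$, and write $n\gamma=\sum n_a\gamma_a$. By (\ref{lifts}),
$h_j(n\gamma)=W_0(n,j)\prod T_{ab}^{n_aj_b}\cdot u(n,0)$, so
\begin{equation}\label{evaluate}
F_c(n\gamma)=\Delta_S^{-1}M(T)_{n,c}\;u(n,0)^{2L}.
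\end{equation}

\begin{proof}[Proof of Theorem \ref{zero}]
The two cases are treated together. In case 1, put $G'=G$ and $D=1$, and ignore all
derivatives below. In case 2, put $G'=G\times\mathbb G_a$ and $D=N$, write $X$ for
the coordinate on $\mathbb G_a$, and replace $\gamma_a$ by $(\gamma_a,x_a)$. The
invariant vector field $\partial=\partial/\partial X-y\,\partial/\partial y$ is
tangent to the fibres over $A$, so it acts on sections of bundles pulled back from
$A$. It satisfies $\partial^t(F_cX^i)=F_c\cdot(d/dX+j)^tX^i$.

Let $d=\dim G'$, and take $\kappa=d\kappa'$ with an integer $\kappa'$ to be chosen.
Suppose the columns are dependent. By (\ref{evaluate}), there is a non-zero linear
combination $F$ of the $F_cX^i$, $0\le i<D$, such that $\partial^tF(n\gamma)=0$ for
all $n\in\{0,\dots,d\kappa'S\}^r$ and $t\le dD$.

For $0\le k\le d$, let $Z_k$ be the closed subscheme of $G'$ defined by the
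translates
$$(\partial^tF)(\,\cdot+n\gamma),\qquad n\in\{0,\dots,k\kappa'S\}^r,\quad t\le kD.$$
Then $Z_0\supset\dots\supset Z_d\ni0$ and $\dim Z_0<d$. So for some $k<d$ the schemes
$Z_k$ and $Z_{k+1}$ have the same dimension $d'$. Let $Y$ be an irreducible
component of $Z_{k+1}$ of dimension $d'$. For $n\in\{0,\dots,\kappa'S\}^r$, the
translate $Y_n=Y+n\gamma$ is a component of $Z_k$. Moreover each defining section of
$Z_k$ vanishes on $Y_n$ together with its first $D$ derivatives along $\partial$.

\smallskip
\noindent{\sl The $Y_n$ are distinct.}
If not, the stabilizer $G''$ of $Y$ contains a point lying over a rational point of
$A$ of infinite order. The multiples of that rational point are Zariski dense in
$A$, because $A$ is simple over $\Q$. Thus $G''$ maps onto $A$. So $G'/G''$ is a
quotient of the kernel of $G'\to A$, and is affine. By (\ref{antiaffine}) the map
$G\to G'/G''$ is constant, so $G\subset G''$. In case 1 this gives $Y=G$,
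contradicting $F\neq0$. In case 2 it gives $Y=G\times\{X_0\}$ for some $X_0$. The
field $\partial$ is transverse to this divisor, so $(X-X_0)^D$ divides $F$. This is
impossible, since $F$ has degree less than $D$ in $X$.

\smallskip
\noindent{\sl An upper bound for their degrees.}
Compactify each factor $\mathbb G_m$ or $\mathbb G_a$ of the fibres by
$\mathbb P^1$. This gives a smooth projective variety $\bar G$, with a projection
to $A$ still called $\pi$. Let $B_b$ be the divisor $y_b=0$, and in case 2 let
$B_\infty$ be the divisor $X=\infty$; in case 1 put $B_\infty=0$. Translations
extend to $\bar G$ and preserve these divisors. Since $\cP_b$ is numerically trivial,
$B_b$ is numerically equivalent to the disjoint divisor $y_b=\infty$. Hence $B_b$ is
nef and its square is numerically zero, and the same holds for $B_\infty$. The sum
of these divisors is relatively ample over $A$. It follows that
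$$\cN=\pi^*\cL^{2L+1}\otimes\mathcal O\Bigl(J\sum_bB_b+DB_\infty\Bigr)$$
is ample, and that $\cN^d\le C_0L^gJ^sD$, where $C_0$ depends only on $A$, $\cL$ and
$s$.

Each defining section of $Z_k$ is a section of
$\cN\otimes\pi^*(\cL\otimes\mathcal Q)^{-1}$ for some
$\mathcal Q\in\operatorname{Pic}^0(A)$. The bundle $\cL\otimes\mathcal Q$ is a
translate of $\cL$, so it is globally generated. Multiplying by its sections shows
that $Z_k$ is cut out in $G'$ by global sections of $\cN$.

Now $d-d'$ general linear combinations of these sections cut out in $G'$ a complete
intersection of dimension $d'$ which contains the scheme $Z_k$. Intersect their
divisors in $\bar G$ one at a time, discarding at each stage the components in
$\bar G\setminus G'$. Discarding can only lower the degree, as $\cN$ is ample. So if
$\ell_n$ is the length of $Z_k$ at the generic point of $Y_n$, then (\ref{balance})
gives
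\begin{equation}\label{bezout}
\sum_n\ell_n\,(\cN^{d'}\cdot\bar Y_n)\le\cN^d\le C_0S^rD.
\end{equation}

\smallskip
\noindent{\sl Each term of {\rm(\ref{bezout})} is at least $D$.}
In case 1 this is clear. In case 2, suppose first that $\partial$ is tangent to
$Y_n$. Then $Y_n$ is stable under the flow of $\partial$, which is translation by a
Zariski dense subgroup of $\mathbb G_m\times\mathbb G_a$. So $Y_n$ is the full
preimage of a subvariety of $A$, and
$$\cN^{d'}\cdot\bar Y_n\ge(\pi^*\cL)^{d'-2}\cdot JB_1\cdot DB_\infty\cdot\bar Y_n\ge D.$$
Suppose instead that $\partial$ is not tangent to $Y_n$. Let $\mathfrak p$ be the
maximal ideal of the local ring of $G'$ along $Y_n$, and choose $h\in\mathfrak p$ with
$\partial h\notin\mathfrak p$. The ideals
$$\mathfrak a_m=\{f:\partial^tf\in\mathfrak p\text{ for all }0\le t<m\}$$
decrease strictly, since $h^m\in\mathfrak a_m\setminus\mathfrak a_{m+1}$. Using local
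frames pulled back from $A$, we see that the ideal of $Z_k$ lies in
$\mathfrak a_{D}$. Hence $\ell_n\ge D$.

\smallskip
It now follows from (\ref{bezout}) that $(\kappa'S)^rD\le C_0S^rD$. This is false if
$\kappa'>C_0$. Adding rows preserves the independence of the columns, so one value of
$\kappa$ serves for both cases.
\end{proof}

\section{Algebraic independence of heights}\label{independence}

\begin{theorem}\label{main}
Let $A$ be an abelian variety of dimension $g$, defined and simple over $\Q$, with
the height pairing of an ample symmetric line bundle. Let $P_1,\dots,P_r$ and
$Q_1,\dots,Q_s$ be two linearly independent families in $A(\Q)$, with $r\ge s\ge1$.
Then
$$\trdeg\Q\bigl(e^{\pair{P_a}{Q_b}}:a\le r,\ b\le s\bigr)\ge
\frac{2rs+g(r+s)}{g(r+s+2g)}-1.$$
\end{theorem}

\begin{proof}
By (\ref{theta}) the left-hand side equals $\trdeg\Q(\theta)$, and the right-hand side
is $a_0-1$. We may assume that $a_0>1$. Let $1<a<a_0$, and apply Lemma
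\ref{criterion} to $M(T)$ with $U=(\C^*)^{rs}$. The first hypothesis was noted after
Definition \ref{matrixdef}, the second is Theorem \ref{zero}, and the third follows
from Lemma \ref{lowrank} with $\eta=(a_0-a)g/4$. So $\trdeg\Q(\theta)\ge a-1$. Let
$a$ tend to $a_0$.
\end{proof}

\begin{corollary}\label{elliptic}
Let $E$ be an elliptic curve over $\Q$, and let $P_1,\dots,P_r\in E(\Q)$ be
independent, with $r\ge2$.

\noindent1. The numbers $e^{\hh(nP)}$, $n\in\Z^r$, generate a field of transcendence
degree at least $r-1$.

\noindent2. There is a non-zero polynomial $\Psi$ on $(\Q^r)^{r-1}$ such that
$$e^{\hh(n^{(1)}P)},\ \dots,\ e^{\hh(n^{(r-1)}P)}$$
are algebraically independent for all integer vectors with
$\Psi(n^{(1)},\dots,n^{(r-1)})\ne0$.
\end{corollary}

\begin{proof}
Take $s=r$ and $Q_a=P_a$ in Theorem \ref{main}. The bound becomes $r/g-1$, which here
is $r-1$. The field $\mathbb F$ generated by the $e^{\pair{P_a}{P_b}}$ is algebraic
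over the field in part 1, by polarization. This proves part 1.

In the $\mathbb F$-vector space $\Omega_{\mathbb F/\Q}$ of differentials, consider
$$\omega(n)=d\log e^{\hh(nP)}=\sum_{a,b}n_an_b\,d\log e^{\pair{P_a}{P_b}},$$
where $d\log f$ means $df/f$. These elements span a space of dimension at least
$r-1$. So $\omega(n^{(1)})\wedge\dots\wedge\omega(n^{(r-1)})$ is a non-zero polynomial
map. Let $\Psi$ be a non-zero composite of this map with a $\Q$-linear functional.
Elements with linearly independent differentials are algebraically independent, which
gives part 2.
\end{proof}

\begin{corollary}\label{numberfield}
Let $A$ be any abelian variety of dimension $g\geq1$ over a number field $K$, with
$A(K)$ of rank $r$, and let $\hh$ be the canonical height of an ample symmetric line
bundle. Then
$$\trdeg\Q\bigl(e^{\hh(P)}:P\in A(K)\bigr)\ge\frac r{g[K:\Q]}-1.$$
\end{corollary}

\begin{proof}
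The Weil restriction $A'$ of $A$ to $\Q$ has dimension $g[K:\Q]$, and $A'(\Q)=A(K)$.
The norm of the given bundle is ample and symmetric on $A'$, and its canonical height
is $[K:\Q]$ times the absolute height $\hh$. Now $A'$ is isogenous to a product of
abelian subvarieties which are simple over $\Q$. For one of these, the ratio of rank
to dimension is at least $r/(g[K:\Q])$. If $r>0$, apply Theorem \ref{main} to that
subvariety, with both families equal to a maximal independent set.
\end{proof}

\section{Transcendence of heights}\label{transcendence}

Theorem \ref{main} concerns exponentials of heights. The matrix $M^+$ allows us to
treat the heights themselves.

\begin{theorem}\label{additive}
Let $A$ be as in Theorem \ref{main}, and let $Q\in A(\Q)$ have infinite order. Then the
group $\{P\in A(\Q):\pair PQ\in\LA\}$ has rank at most $g^2$.
\end{theorem}

\begin{proof}
Suppose that the group contains independent points $P_1,\dots,P_r$ with $r>g^2$. Use
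the notation above with $s=1$ and $Q_1=Q$, so that $a_0>1$. By (\ref{theta}) there are
real algebraic numbers $x_1,\dots,x_r$ for which the numbers $T_a=\theta_{a1}e^{x_a}$
are algebraic. Choose $a>1$ so close to $1$ that
\begin{equation}\label{choicea}
(a-a_0)g/2+(a-1)<0.
\end{equation}
Put $\psi_{ij}(X)=X^ie^{jX}$. Since $M(T)_{n,c}=M(\theta)_{n,c}\,e^{j\,n\cdot x}$,
\begin{equation}\label{hadamard}
M^+(T,x)_{(n,t),(c,i)}=M(\theta)_{n,c}\cdot\psi_{ij}^{(t)}(n\cdot x).
\end{equation}

Choose $R=O(S)$ with $|n\cdot x|+1\le R$ for every row. On the disc $|X|\le2R$ we have
$|\psi_{ij}|\le e^{O(N\log N)}$. Replace $\psi_{ij}$ by its Taylor polynomial at $0$ of
degree $m=\lceil4N^a\rceil$. By Cauchy's inequalities, this changes the last factor of
(\ref{hadamard}) by at most
$$t!\,2^{-m}e^{O(N\log N)}\le\exp(-2N^a)$$
for large $S$. After this replacement the last factor forms a matrix of rank at most
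$m+1$, since each monomial $X^k$ contributes a matrix of rank at most one.

Approximate the first factor of (\ref{hadamard}) by Lemma \ref{lowrank}. Both factors
have modulus at most $e^{O(N\log N)}$, and the rank of an entrywise product is at most
the product of the ranks. So $M^+(T,x)$ is $\exp(-N^a)$-close to a matrix of rank
$$O\bigl(\nu N^{(a-a_0)g/2}N^a\bigr)=O\bigl(\nu N\cdot N^{(a-a_0)g/2+(a-1)}\bigr).$$
The matrix $M^+$ has $\nu N$ columns. By (\ref{choicea}) and Theorem \ref{zero}, Lemma
\ref{criterion} applies at the point $(T,x)$, and gives $\trdeg\Q(T,x)\ge a-1>0$. But
this point is algebraic.
\end{proof}

For an elliptic curve, the bound $g^2=1$ is exactly what is needed to make each
exceptional direction isolated.

\begin{theorem}\label{finite}
Let $E$ be an elliptic curve over $\Q$, and let $\Gamma\subset E(\Q)$ be a subgroup of
rank $r\ge1$. The points $P\in\Gamma$ with $\hh(P)\in\LA$ lie in at most $2^{r-1}$
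subgroups of rank one.
\end{theorem}

\begin{proof}
The height pairing induces a symmetric $\Q$-bilinear map from $V=\Gamma\otimes\Q$ to a
finite-dimensional subspace of the $\Q$-vector space $\R/\LA$. In a basis of that
subspace it is given by rational bilinear forms $\beta_1,\dots,\beta_m$. Let
$Z\subset\mathbb P(V)$ be the scheme defined by the quadrics $\beta_i(P,P)=0$. A point
$P$ of infinite order has $\hh(P)\in\LA$ if and only if its class lies in $Z(\Q)$. The
tangent space to $Z$ at such a class is
$$\{P'\in V:\beta_i(P,P')=0\text{ for all }i\}/\Q P,$$
and this is zero by Theorem \ref{additive}. So every rational point of $Z$ is an isolated
point of $Z$. An intersection of quadrics in $\mathbb P^{r-1}$ has at most $2^{r-1}$
isolated points. Indeed they remain isolated in the intersection of $r-1$ general linear
combinations of the quadrics, and B\'ezout's inequality \cite[Example 12.3.1]{Fulton}
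applies.
\end{proof}

If $\hh(P)\notin\LA$, then neither $\hh(P)$ nor $e^{\hh(P)}$ is algebraic. This completes
the proof of the second theorem of the introduction.

\begin{remark}\label{rankone}
For $g=r=s=1$, formula (\ref{azero}) gives $a_0=1$. The gain from the Fourier series
and the size of the division values then have the same order $S^2$, and the argument
gives no contradiction. This is why the exceptional subgroups remain.
\end{remark}

\section{Heights, entropy and the duplication map}

Let $P\in E(\Q)$ have infinite order, and write $x(2^nP)=a_n/b_n^2$ in lowest terms on
an integral Weierstrass model. Let $\mathbf T_P$ be the sequence of maps $x\mapsto b_nx$
on $\R$. By \cite[Sect.~5]{EEW}, the entropy of $\mathbf T_P$ with respect to the rate
$4^n$ is $\hh(P)$. We finish by describing the set of these entropies.

\begin{corollary}\label{spectrum}
Let $E$ be an elliptic curve over $\Q$ of rank $r\ge2$.

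\noindent1. For $P$ outside at most $2^{r-1}$ subgroups of rank one, the entropy of
$\mathbf T_P$ is not a rational linear combination of entropies of automorphisms of
finite-dimensional solenoids.

\noindent2. The entropies span a subspace of $\R/\LL$ of dimension at least $r-1$ over
$\Q$.

\noindent3. If $r\ge3$, then $\hh$ is not a real multiple of a rational quadratic form,
and the differences $\hh(P)-\hh(Q)$ with $P,Q\in E(\Q)$ are dense in $\R$.

\noindent4. If $r\ge5$, then the gaps between consecutive values of $\hh$ on $E(\Q)$ tend
to zero.
\end{corollary}

\begin{proof}
Solenoid entropies lie in $\LL$, so part 1 follows from Theorem \ref{finite}. A linear
relation modulo $\LL$ between heights gives an algebraic relation between their
exponentials, so part 2 follows from Corollary \ref{elliptic}. For $r\ge3$, part 2 gives
two heights with irrational ratio, which is the first claim in part 3.

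A non-degenerate indefinite real quadratic form in at least three variables, which is not
a multiple of a rational form, takes a dense set of values at integer points (Margulis's
theorem; see \cite{DM}). Apply this to $\hh(P)-\hh(Q)$, a form in $2r$ variables. Finally,
G\"otze \cite{Gotze} proved that the gaps between the values at integer points tend to zero
for any positive definite form in at least five variables which is not a multiple of a
rational form. This gives part 4.
\end{proof}

\begin{example}
1. Let $f$ be the rational map of degree $4$ with $f(x(P))=x(2P)$. Its canonical height
satisfies $\hh_f(x(P))=2\hh(P)$. The same $f$ arises from every quadratic twist of $E$, and
every rational number is the $x$-coordinate of a rational point on some twist. On each
twist, Theorem \ref{finite} settles both of Silverman's questions for $f$ outside finitely
many subgroups of rank one.

\noindent2. The curve $y^2+y=x^3+x^2-2x$ has rank $2$. Among any three pairwise independent
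rational points on it, there is one for which $\hh(P)$ and $e^{\hh(P)}$ are both
transcendental.

\noindent3. The curve $y^2+y=x^3-7x+6$ has rank $3$. If $P_1,P_2,P_3$ is a basis, then two
of the six numbers $e^{\hh(P_a)}$ and $e^{\hh(P_a+P_b)}$, $a<b$, are algebraically
independent. By Theorem \ref{additive}, no three independent rational points on this curve,
or on any elliptic curve over $\Q$, are mutually orthogonal.
\end{example}

\end{document}
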